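\documentclass[reqno,a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{enumitem}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\newlist{thm_enum}{enumerate}{1}
\setlist[thm_enum]{label=\normalfont(\alph*)}

\newcommand{\IN}{\mathbb{N}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IE}{\mathbb{E}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\Norm}[1]{\Bigl\lVert#1\Bigr\rVert}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\sign}{sign}

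\begin{document}

\title[The sharp $K$-convexity theorem]{Holomorphy via the Asymptotic Behaviour at Infinity and the Sharp $K$-Convexity Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Pisier deduced from the Kato--Beurling theorem that Banach spaces of non-trivial type are $K$-convex. We give a short real-variable proof, based on the behaviour of the heat semigroup of the discrete cube for large times, which yields the optimal bound. If $X$ has type $p>1$ with constant $\tau_p(X)$, then $K(X) \le 2(8\tau_p(X))^{p'/2}$, and the exponent cannot be improved. Every Banach space contains a uniformly isomorphic copy of $\ell^1_N$ with $N$ of order $K(X)^2$. We further show that $K(X)$ is, up to absolute constants, the reciprocal of the angle on which the $X$-valued heat semigroup is bounded by~$2$. Finally, we disprove the vector-valued heat smoothing conjecture of Mendel and Naor: for every $p \neq 2$ it fails in a quotient of $L^p$, and we find the exact exponent which replaces the conjectured one.
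\end{abstract}

\maketitle

\section{Introduction}

In 1982, G.~Pisier proved that a Banach space $X$ of non-trivial type is $K$-convex~\cite{Pis82}. This means that the projection onto the span of the Rademacher functions is bounded on $L^2([0,1];X)$; its norm $K(X)$ is the \emph{$K$-convexity constant}. The result is the best known application of the theorem of T.~Kato~\cite{Kat70} and A.~Beurling~\cite{Beu70}, which recognizes a holomorphic semigroup by its behaviour for small times. S.~Fackler~\cite{Fac13} extended the Kato--Beurling theorem to $\mathcal{R}$-analytic semigroups, and Pisier's theorem is in turn an ingredient of his extrapolation theorem for these semigroups.

Pisier's argument first shows that the heat semigroup $(e^{-t\Delta})_{t \ge 0}$ of the cube $\{-1,1\}^n$ extends holomorphically, with values in $X$, to a sector of some angle $\phi$ independent of $n$. The Rademacher projection is then recovered by integration over a vertical segment of length $2\pi$ inside the sector, which costs a factor $e^{\pi/\tan\phi}$; see~\cite{Mau03} or~\cite[Section~7.4]{HNVW17}. The resulting bounds are at least exponential in a power of the type $p$ constant $\tau_p(X)$. For $p=2$ a linear bound for the Gaussian projection is classical~\cite{Tom89}. For $p<2$ we know of no earlier polynomial bound. The estimate $K(X) \le C\log(1+\dim X)$, which is also due to Pisier and is sharp by~\cite{Bou84}, does not involve the type. Recent work has added qualitative information, on the functional calculus of the vector-valued Ornstein--Uhlenbeck operator~\cite{Nee26} and on $K$-convexity in terms of cotype~\cite{Ope26}.

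The first aim of this article is to find the true dependence. We show in Theorem~\ref{thm:sharp} that
\begin{equation}\label{eq:main}
	K(X) \le 2\bigl(8\tau_p(X)\bigr)^{p'/2} \qquad \Bigl(1 < p \le 2,\ \frac1p + \frac1{p'} = 1\Bigr),
\end{equation}
and that every Banach space contains a $C$-isomorphic copy of $\ell^1_N$ for all $N \le cK(X)^2$, where $c$ and $C$ are absolute constants. Both exponents are optimal. The proof of~\eqref{eq:main} uses no complex analysis. In place of the Kato--Beurling condition at $t=0$ it uses a condition at $t=\infty$: if the semigroup is within $\frac14$ of its limit at one time $t$, uniformly in $n$, then $K(X) \le e^t$.

Secondly, we reverse the classical order and deduce holomorphy from $K$-convexity. It turns out that, up to absolute constants,
\[
	K(X) \asymp e^{t(X)} \asymp \frac{1}{\phi(X)},
\]
where $t(X)$ is the first time with the above property and $\phi(X)$ is the largest angle on which the semigroup is bounded by $2$ (Theorem~\ref{thm:angle}).

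Thirdly, we decide how much decay this holomorphy produces. In their construction of super-expanders, M.~Mendel and A.~Naor~\cite[Section~5]{MN14} showed that for $K$-convex $X$ and $1<q<\infty$ there are $c, C>0$ and $\kappa \ge 1$ with
\begin{equation}\label{eq:MN}
	\norm{e^{-t\Delta}f}_q \le C e^{-ck\min\{t,t^{\kappa}\}}\norm{f}_q \qquad (t \ge 0)
\end{equation}
for all $n$, $k$ and all $f \colon \{-1,1\}^n \to X$ whose Walsh coefficients of degree less than $k$ vanish. They asked whether one can always take $\kappa=1$. This has become known as the \emph{heat smoothing conjecture}; partial positive results are due to S.~Heilman, E.~Mossel and K.~Oleszkiewicz~\cite{HMO17} and to A.~Eskenazis and P.~Ivanisvili~\cite{EI20}. We show in Theorem~\ref{thm:counter} that it is false, even for UMD-spaces. For each $p \in (1,\infty)$ with $p \ne 2$ there is a quotient of $L^p$ in which the best exponent for $q=p$ is
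\begin{equation}\label{eq:kappa}
	\kappa_p \coloneqq \frac{\pi}{2\alpha_p} > 1, \qquad \text{where } \alpha_p \coloneqq \arcsin\frac{2\sqrt{p-1}}{p}.
\end{equation}
The scalar case of the conjecture is not decided here.

We prove the criterion at infinity for general commuting projections in Section~\ref{sec:criterion} and specialize to the cube afterwards. All Banach spaces are non-zero. They may be real or complex in Sections~\ref{sec:criterion} and~\ref{sec:sharp}, and they are complex from Section~\ref{sec:angle} on.

\section{A criterion at infinity for product semigroups}\label{sec:criterion}

Let $P_1, \ldots, P_n$ be commuting projections of norm at most one on a Banach space $Y$. For $A \subseteq \{1,\ldots,n\}$ and a scalar $z$ we put
\[
	T_A(z) \coloneqq \prod_{i \in A}\bigl(P_i + z(\Id - P_i)\bigr), \qquad T(z) \coloneqq T_{\{1,\ldots,n\}}(z).
\]
Then $T$ is an operator-valued polynomial of degree at most $n$. The family $(T(e^{-t}))_{t \ge 0}$ is the contraction semigroup generated by $-\sum_i(\Id - P_i)$, and $T(0)$ is its limit as $t \to \infty$.

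Let $p_0, \ldots, p_k \ge 0$ have sum one. A \emph{random partition} $A_0, \ldots, A_k$ with these weights is obtained by putting each index, independently of the others, into $A_j$ with probability $p_j$. Every factor of $T(z)$ is an affine function of $z$, so independence gives
\begin{equation}\label{eq:average}
	\IE \prod_{j=0}^k T_{A_j}(z_j) = T\Bigl(\sum_{j=0}^k p_j z_j\Bigr).
\end{equation}
Averages over random sets of projections are already used in~\cite{Pis82}. Our point is that~\eqref{eq:average} turns products of operators into finite differences in the variable $z$. For a polynomial $Q$ we write $(D_uQ)(z) \coloneqq Q(z+u) - Q(z)$.

\begin{lemma}\label{lem:differences}
Let $0<r \le 1$ and $\epsilon>0$, and suppose that
\begin{equation}\label{eq:gap}
	\norm{T_A(r) - T_A(0)} \le \epsilon \qquad \text{for all } A \subseteq \{1,\ldots,n\}.
\end{equation}
Then $\norm{(D_{u_1}\cdots D_{u_k}T)(0)} \le \epsilon^k$ whenever $u_1, \ldots, u_k \ge 0$ and $u_1 + \cdots + u_k \le r$.
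\end{lemma}
\begin{proof}
Take a random partition with weights $p_j = u_j/r$ for $1 \le j \le k$ and $p_0 = 1 - \sum_{j \ge 1} p_j$. The operator
\[
	T_{A_0}(0)\prod_{j=1}^k\bigl(T_{A_j}(r) - T_{A_j}(0)\bigr)
\]
has norm at most $\epsilon^k$. We expand the product and apply~\eqref{eq:average} to each term. This shows that its expectation equals
\[
	\sum_{J \subseteq \{1,\ldots,k\}}(-1)^{k-\abs{J}}\, T\Bigl(\sum_{j \in J}u_j\Bigr) = (D_{u_1}\cdots D_{u_k}T)(0). \qedhere
\]
\end{proof}

The next theorem recovers the derivative from these differences. Its bound does not depend on $n$.

\begin{theorem}[Criterion at infinity]\label{thm:criterion}
If~\eqref{eq:gap} holds with $0<\epsilon<1$, then
\[
	\norm{T'(0)} \le \frac{\epsilon}{r(1-\sqrt{\epsilon})^2}.
\]
In particular, $\norm{T'(0)} \le 1/r$ if~\eqref{eq:gap} holds with $\epsilon = \frac14$.
\end{theorem}
\begin{proof}
For $h>0$ consider the following operators on polynomials:
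\[
	(M_hQ)(z) \coloneqq \frac1h\int_0^h Q(z+u)\,du, \qquad N_h \coloneqq \Id - M_h = -\frac1h\int_0^h D_u\,du.
\]
They commute with each other, with the $D_u$ and with differentiation. Moreover, $M_hQ' = h^{-1}D_hQ$, and $N_h$ lowers the degree. For any $h_1, \ldots, h_n>0$ we have the telescoping identity
\[
	\Id = \sum_{k=1}^n M_{h_k}N_{h_1}\cdots N_{h_{k-1}} + N_{h_1}\cdots N_{h_n}.
\]
The last term annihilates $T'$, whose degree is less than $n$. Hence,
\begin{equation}\label{eq:telescope}
	T'(0) = \sum_{k=1}^n \frac{1}{h_k}\bigl(D_{h_k}N_{h_1}\cdots N_{h_{k-1}}T\bigr)(0).
\end{equation}
Put $q = \sqrt{\epsilon}$ and $h_k = r(1-q)q^{k-1}$, so that $\sum_k h_k \le r$. Up to sign, the operator $(D_{h_k}N_{h_1}\cdots N_{h_{k-1}}T)(0)$ is an average of the operators $(D_{h_k}D_{u_1}\cdots D_{u_{k-1}}T)(0)$ with $0 \le u_j \le h_j$. By Lemma~\ref{lem:differences} its norm is at most $\epsilon^k$. Therefore~\eqref{eq:telescope} yields
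\[
	\norm{T'(0)} \le \sum_{k=1}^{\infty}\frac{q^{2k}}{r(1-q)q^{k-1}} = \frac{q^2}{r(1-q)^2}. \qedhere
\]
\end{proof}

\begin{remark}[On Beurling's analyticity theorem]
The idea that geometric bounds for high order differences force regularity is Beurling's~\cite{Beu70}, and the $M_h$ are the usual Steklov means. In the Kato--Beurling theorem one takes differences with respect to $t$. We take them with respect to $z=e^{-t}$, at the point $z=0$. The semigroup law gives no access to these, but~\eqref{eq:average} does.
\end{remark}

Let $\epsilon_1, \epsilon_2, \ldots$ be independent random signs. For $m \in \IN$ we denote by $\beta_m(Y)$ the least constant such that
\[
	\Bigl(\IE\Norm{\sum_{k=1}^m\epsilon_ky_k}^2\Bigr)^{1/2} \le \beta_m(Y)\Bigl(m\sum_{k=1}^m\norm{y_k}^2\Bigr)^{1/2}
\]
for all $y_1, \ldots, y_m \in Y$. The \emph{type $p$ constant} $\tau_p(Y)$ is the least constant for which the left hand side is at most $\tau_p(Y)(\sum_k\norm{y_k}^p)^{1/p}$, for all $m$. By H\"older's inequality,
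\begin{equation}\label{eq:type}
	\beta_m(Y) \le \tau_p(Y)\,m^{-1/p'}.
\end{equation}

\begin{corollary}\label{cor:abstract}
If $\beta_m(Y) \le \frac1{16}$, then all commuting contractive projections $P_1, \ldots, P_n$ on $Y$ satisfy
\[
	\Norm{\sum_{i=1}^n(\Id - P_i)\prod_{j \ne i}P_j} \le m.
\]
\end{corollary}
\begin{proof}
The operator in question is $T'(0)$. Fix $A$ and $y \in Y$, and let $A_1, \ldots, A_m$ be a random partition of $A$ with equal weights. Put $y_k = (T_{A\setminus A_k}(0) - T_A(0))y$, so that $\norm{y_k} \le 2\norm{y}$. By~\eqref{eq:average},
\[
	\bigl(T_A(1/m) - T_A(0)\bigr)y = \IE\,\frac1m\sum_{k=1}^m y_k.
\]
Now fix the partition. For $J \subseteq \{1,\ldots,m\}$ let $\Pi_J$ be the product of the $P_i$ with $i \in \bigcup_{k \notin J}A_k$. Then $\Pi_Jy_k = y_k$ for $k \in J$ and $\Pi_Jy_k = 0$ otherwise. With $J = \{k : \epsilon_k=1\}$ we get $\sum_k y_k = (\Pi_J - \Pi_{J^c})\sum_k\epsilon_ky_k$. Averaging over the signs gives $\norm{\sum_ky_k} \le 4\beta_m(Y)m\norm{y}$. Thus~\eqref{eq:gap} holds with $r = 1/m$ and $\epsilon=\frac14$.
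\end{proof}

Since $\beta_m(L^2(X)) = \beta_m(X)$, this already proves Pisier's theorem with a polynomial bound, and it does so for the first Hoeffding projection of an arbitrary product probability space. On the cube one can gain a square root.

\section{The sharp form of the \texorpdfstring{$K$}{K}-convexity theorem}\label{sec:sharp}

Let $\Omega_n = \{-1,1\}^n$ carry the uniform probability. Every $f \colon \Omega_n \to X$ has a Walsh expansion $f = \sum_S\widehat f(S)w_S$, where $w_S(\omega) = \prod_{i \in S}\omega_i$. We write $\norm{f}_q$ for the norm in $L^q(\Omega_n;X)$; operator norms refer to $q=2$ unless we say otherwise. From now on $P_i$ is the average over the $i$-th coordinate. Then
\[
	T(z) = \sum_{d=0}^n z^dR_d, \qquad R_df \coloneqq \sum_{\abs{S}=d}\widehat f(S)w_S,
\]
and $T(e^{-t}) = e^{-t\Delta}$ for $\Delta \coloneqq \sum_d dR_d$. In this notation
\[
	K(X) = \sup_n\norm{R_1} = \sup_n\norm{T'(0)}.
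\]
The operator $T_A(z)$ is the operator $T(z)$ of the smaller cube $\{-1,1\}^A$, acting with the other variables frozen. By Fubini's theorem, norm estimates which hold on all cubes therefore pass to the $T_A$. So Theorem~\ref{thm:criterion} gives
\begin{equation}\label{eq:cube}
	\sup_n\norm{T(r) - T(0)} \le \tfrac14 \quad\Longrightarrow\quad K(X) \le \frac1r \qquad (0<r\le1).
\end{equation}

We verify the hypothesis by writing a point of the cube as the majority of $m$ independent points. Put $r_m \coloneqq \frac1m\IE\abs{\epsilon_1 + \cdots + \epsilon_m}$. Khintchine's inequality with the best constant~\cite{Sza76} gives $r_m \ge (2m)^{-1/2}$.

\begin{lemma}\label{lem:majority}
For all $m$ and $n$ one has $\norm{T(r_m) - T(0)} \le 2\beta_m(X)$.
\end{lemma}
\begin{proof}
Let $\omega^0, \ldots, \omega^m$ be independent uniform points of $\Omega_n$ and define $\mu \in \Omega_n$ by
\[
	\mu_i \coloneqq \sign\bigl(\tfrac12\omega_i^0 + \omega_i^1 + \cdots + \omega_i^m\bigr).
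\]
Then $\mu$ is uniformly distributed. By symmetry, $\IE(\omega_i^k \mid \mu_i) = r_m\mu_i$ for $1 \le k \le m$. Different coordinates are independent, so $\IE(f(\omega^k)\mid\mu) = (T(r_m)f)(\mu)$ for all $f \colon \Omega_n \to X$. Consequently,
\[
	\bigl((T(r_m) - T(0))f\bigr)(\mu) = \IE\Bigl(\frac1m\sum_{k=1}^m\bigl(f(\omega^k) - \IE f\bigr) \Bigm| \mu\Bigr).
\]
Jensen's inequality and the standard symmetrization inequality give
\[
	\norm{(T(r_m) - T(0))f}_2 \le \frac2m\Bigl(\IE\Norm{\sum_{k=1}^m\epsilon_kf(\omega^k)}^2\Bigr)^{1/2} \le 2\beta_m(X)\norm{f}_2. \qedhere
\]
\end{proof}

For the last part of the next theorem we use a result of J.~Elton~\cite{Elt83}, extended to complex scalars by A.~Pajor~\cite{Paj83}. It says that for every $\delta>0$ there are $c_\delta, C_\delta>0$ with the following property: if $y_1, \ldots, y_m$ lie in the unit ball of a Banach space and $\IE\norm{\sum_k\epsilon_ky_k} \ge \delta m$, then at least $c_\delta m$ of these vectors form a sequence which is $C_\delta$-equivalent to the unit vector basis of $\ell^1$ of the same length.

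\begin{theorem}[Sharp $K$-convexity theorem]\label{thm:sharp}
Let $X$ be a Banach space.
\begin{thm_enum}
	\item If $\beta_m(X) \le \frac18$, then $K(X) \le \sqrt{2m}$.
	\item If $X$ has type $p \in (1,2]$, then $K(X) \le 2(8\tau_p(X))^{p'/2}$.
	\item There are absolute constants $c, C>0$ such that $X$ contains a $C$-isomorphic copy of $\ell^1_N$ for every positive integer $N \le cK(X)^2$.
\end{thm_enum}
\end{theorem}
\begin{proof}
Part (a) follows from Lemma~\ref{lem:majority} and~\eqref{eq:cube}. For (b) take $m = \lceil(8\tau_p(X))^{p'}\rceil$. Then $m \le 2(8\tau_p(X))^{p'}$, and $\beta_m(X) \le \frac18$ by~\eqref{eq:type}.

For (c) we may assume $K(X) \ge 2$, by choosing $c \le \frac14$. Let $m < K(X)^2/2$ be a positive integer. By (a) there are $x_1, \ldots, x_m$ with $\sum_k\norm{x_k}^2 = m$ and $(\IE\norm{\sum_k\epsilon_kx_k}^2)^{1/2} > m/8$. The norms of those $x_k$ with $\norm{x_k}>32$ add up to at most $m/32$. We replace these vectors by zero and divide the others by $32$. This gives $y_1, \ldots, y_m$ in the unit ball with $(\IE\norm{\sum_k\epsilon_ky_k}^2)^{1/2} \ge 3m/1024$. Since $\norm{\sum_k\epsilon_ky_k} \le m$, the Elton--Pajor theorem applies with $\delta = (3/1024)^2$. Finally, $m$ can be chosen at least $K(X)^2/4$ if $K(X)$ is finite, and arbitrarily large otherwise.
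\end{proof}

\begin{remark}[On the optimality of the exponents]
Let $n$ be odd, $X_n = \ell^\infty(\Omega_n)$ and $\langle\omega,\eta\rangle = \sum_i\omega_i\eta_i$. The function $f(\omega) = \sign\langle\omega,\cdot\rangle$ has norm one, and $(R_1f)(\omega) = r_n\langle\omega,\cdot\rangle$. Hence,
\[
	K(X_n) \ge nr_n \ge \sqrt{n/2}.
\]
On the other hand, it is well-known that $\tau_2(X_n) \le C_0\sqrt n$ for an absolute constant $C_0$. Let $\norm{x_1} \ge \norm{x_2} \ge \cdots$ and $s = (\sum_k\norm{x_k}^p)^{1/p}$. Then $\sum_{k \le n}\norm{x_k} \le n^{1/p'}s$ and $(\sum_{k>n}\norm{x_k}^2)^{1/2} \le n^{1/2-1/p}s$. It follows that $\tau_p(X_n) \le (1+C_0)n^{1/p'}$, and so
\[
	K(X_n) \ge \frac1{\sqrt2}\Bigl(\frac{\tau_p(X_n)}{1+C_0}\Bigr)^{p'/2}.
\]
As $K(X_n) \to \infty$, and hence $\tau_p(X_n) \to \infty$, the exponent in (b) is optimal for every $p$. If $X_n$ contains a $C$-isomorphic copy of $\ell^1_N$, then $\sqrt N \le C\tau_2(X_n)$, whence $N \le 2C^2C_0^2K(X_n)^2$. So the exponent in (c) is optimal too.
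\end{remark}

\section{The angle of holomorphy of the heat semigroup}\label{sec:angle}

We now compare $K(X)$ with two quantities attached to the semigroup:
\begin{align*}
	t(X) &\coloneqq \inf\bigl\{t \ge 0 : \sup_n\norm{e^{-t\Delta} - R_0} \le \tfrac14\bigr\}, \\
	\phi(X) &\coloneqq \sup\bigl\{\phi \in [0,\tfrac\pi4] : \sup_n\norm{e^{-w\Delta}} \le 2 \text{ whenever } \abs{\arg w} \le \phi\bigr\}.
\end{align*}
It is known that each of the conditions $t(X)<\infty$ and $\phi(X)>0$ characterizes $K$-convexity; compare~\cite{Pis82} and~\cite[Section~5]{MN14}. The following theorem shows that there is no quantitative loss in either characterization.

\begin{theorem}\label{thm:angle}
Let $K = K(X)<\infty$ and $\delta = 1/(2eK)$.
\begin{thm_enum}
	\item $\sup_n\norm{T(z)} \le 2$ on the rhombus $\{z \in \IC : \abs{\Im z} \le \delta(1-\abs{\Re z})\}$.
	\item $K \le e^{t(X)} \le 14K$.
	\item $1/(7K) \le \phi(X) \le 14/K$.
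\end{thm_enum}
\end{theorem}
\begin{proof}
We begin with a standard estimate. Let $A_1, \ldots, A_d$ be a random partition with equal weights. The operator $\prod_jT_{A_j}'(0)$ has norm at most $K^d$. It fixes $w_S$ if $S$ meets every $A_j$ in exactly one point, and it annihilates $w_S$ otherwise. So its expectation is $d!\,d^{-d}R_d$, and
\begin{equation}\label{eq:Rd}
	\norm{R_d} \le (eK)^d.
\end{equation}
Next, put $M(z) = \sup_n\norm{T(z)}$. For $\sigma \in [-1,1]$ the operator $T_A(\sigma)$ is an average of sign changes and therefore a contraction. Hence~\eqref{eq:average} gives
\begin{equation}\label{eq:star}
	M(sz + (1-s)\sigma) \le M(z) \qquad (z \in \IC,\ \sigma \in [-1,1],\ s \in [0,1]).
\end{equation}

(a) By~\eqref{eq:Rd} we have $M(z) \le 2$ for $\abs z \le \delta$. Now apply~\eqref{eq:star} with $z = \pm i\delta$.

(b) The first inequality is~\eqref{eq:cube}. For $r = 1/(5eK)$ we get $\norm{T(r) - R_0} \le \sum_{d \ge 1}5^{-d} = \frac14$ from~\eqref{eq:Rd}, and $5e<14$.

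(c) Let $w = t+iy$ with $\abs y \le \delta t$, and let $z = e^{-w}$. Then
\[
	\abs{\Im z} \le \delta te^{-t} \le \delta(1-e^{-t}) \le \delta(1-\abs{\Re z}).
\]
By (a), $\phi(X) \ge \arctan\delta \ge \pi\delta/4 \ge 1/(7K)$. Conversely, let $0<\phi<\phi(X)$ and $z = e^{-1+i\tan\phi}$. Then $M(z), M(\bar z) \le 2$. By~\eqref{eq:star}, $M \le 2$ on the quadrilateral with vertices $-1, z, 1, \bar z$. Each of its sides has distance at least $\frac12\Im z = \sin(\tan\phi)/(2e) \ge \phi/7$ from the origin. Cauchy's estimate for $T'(0)$ gives $K \le 14/\phi$.
\end{proof}

\begin{remark}[A zero-two law at infinity]
The limit of $\sup_n\norm{e^{-t\Delta} - R_0}$ as $t \to \infty$ is either $0$ or $2$. It is $0$ if $K(X)<\infty$, by~\eqref{eq:Rd}. Otherwise $X$ contains the spaces $\ell^1_N$ uniformly and hence, by James's blocking argument, almost isometrically. Let $f(\omega)$ be the unit vector of $\ell^1(\Omega_n)$ at $\omega$. Then $\norm{(T(r) - R_0)f}_2$ is the $\ell^1$-distance between the uniform distribution on $\Omega_n$ and the product distribution with mean $r$. For $r>0$ it tends to $2$ as $n \to \infty$, by the law of large numbers.
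\end{remark}

\section{A counterexample to the heat smoothing conjecture}\label{sec:counter}

Let $\mathcal{T}_k(X)$ be the \emph{tail space} of all functions $f \colon \Omega_n \to X$, with $n$ arbitrary, such that $\widehat f(S) = 0$ for $\abs S<k$. For $0<\alpha \le \frac\pi2$ we consider the sector and the lens
\[
	\Sigma_\alpha \coloneqq \{w \ne 0 : \abs{\arg w}<\alpha\}, \qquad \Lambda_\alpha \coloneqq \Bigl\{z : \frac{1-z}{1+z} \in \Sigma_\alpha\Bigr\}.
\]
The passage from holomorphy to decay is due to Mendel and Naor~\cite{MN14}. We recall it in the form given by Eskenazis and Ivanisvili~\cite{EI20}.

\begin{lemma}\label{lem:schwarz}
Let $\kappa = \pi/(2\alpha)$ and suppose that $T(z)$ has norm at most $M$ on $L^q(\Omega_n;X)$ for all $z \in \Lambda_\alpha$ and all $n$. Then
\[
	\norm{e^{-t\Delta}f}_q \le M\exp\bigl(-2k\tanh^\kappa(t/2)\bigr)\norm f_q \qquad (t \ge 0,\ f \in \mathcal{T}_k(X)).
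\]
\end{lemma}
\begin{proof}
With $w = (1-z)/(1+z)$, the function $b(z) = (1-w^\kappa)/(1+w^\kappa)$ maps $\Lambda_\alpha$ conformally onto the unit disc, and $b(0)=0$. As $z \mapsto T(z)f$ vanishes to order $k$ at zero, the Schwarz lemma gives $\norm{T(z)f}_q \le M\abs{b(z)}^k\norm f_q$. For $z = e^{-t}$ we have $w = \tanh(t/2)$ and $0 \le b(z) \le \exp(-2w^\kappa)$.
\end{proof}

The rhombus in Theorem~\ref{thm:angle} contains $\Lambda_{\arctan\delta}$, and $\pi/(2\arctan\delta) \le 2/\delta$. This gives an explicit exponent in~\eqref{eq:MN}.

\begin{corollary}\label{cor:tail}
If $X$ is $K$-convex, the estimate of Lemma~\ref{lem:schwarz} holds with $q=2$, $M=2$ and $\kappa = 4eK(X)$.
\end{corollary}

We now show that the exponent produced by Lemma~\ref{lem:schwarz} can be the true one. Recall the definition~\eqref{eq:kappa} of $\alpha_p$ and $\kappa_p$.

\begin{theorem}\label{thm:counter}
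Let $p \in (1,\infty)$ with $p \ne 2$.
\begin{thm_enum}
	\item There are a quotient $X$ of $L^p[0,1]$ and a constant $c>0$ with the following property. For every $k \ge 2$ there are non-zero $f, g \in \mathcal{T}_k(X)$ such that, for all $q \in [1,\infty]$,
	\begin{align*}
		\norm{e^{-t\Delta}f}_q &\ge c\norm f_q \qquad (0 \le t \le k^{-1/\kappa_p}), \\
		\norm{\Delta g}_q &\le c^{-1}k^{1/\kappa_p}\norm g_q.
	\end{align*}
	In particular, \eqref{eq:MN} fails in $X$ for every $\kappa<\kappa_p$ and every $q$.
	\item Conversely, in every quotient $X$ of $L^p[0,1]$ the estimate of Lemma~\ref{lem:schwarz} holds with $q=p$, $M=1$ and $\kappa=\kappa_p$.
\end{thm_enum}
\end{theorem}

Quotients of $L^p$ are uniformly convex UMD-spaces, and in particular they are $K$-convex. For the proof we abbreviate $\alpha = \alpha_p$, $\kappa = \kappa_p$ and $\psi = \frac\pi2-\alpha$, and we let $\Gamma$ be the closure of $\Sigma_\psi$. Note that
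\[
	\tan\psi = \frac{\abs{p-2}}{2\sqrt{p-1}}.
\]
We need two lemmas. The first one uses complex exponentials of Gaussian variables, which are the familiar test functions of complex hypercontractivity~\cite{Wei79,Epp89}. We write $\gamma_n$ for the standard Gaussian measure on $\IR^n$.

\begin{lemma}\label{lem:factor}
For $\lambda \in \Gamma$ and $n \in \IN$ there are maps $u$ and $v$ from $\Omega_n$ into the unit spheres of $L^p(\gamma_n)$ and $L^{p'}(\gamma_n)$, respectively, such that
\[
	\int u(\omega)v(\eta)\,d\gamma_n = \exp\Bigl(-\lambda\Bigl(1-\frac{\langle\omega,\eta\rangle}{n}\Bigr)\Bigr) \qquad (\omega, \eta \in \Omega_n).
\]
\end{lemma}
\begin{proof}
For real $x, y$ put $a = x+iy$ and $a' = (p-1)x-iy$. The product
\[
	aa' = (p-1)x^2 + y^2 + i(p-2)xy
\]
ranges over all of $\Gamma$. Choose $x$ and $y$ with $aa' = \lambda$. The functions $G_\omega(\xi) = n^{-1/2}\sum_i\omega_i\xi_i$ on $(\IR^n,\gamma_n)$ are standard Gaussian variables with covariances $\rho = \langle\omega,\eta\rangle/n$. Put
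\[
	u(\omega) = \exp\bigl(aG_\omega - \tfrac12px^2\bigr), \qquad v(\eta) = \exp\bigl(a'G_\eta - \tfrac12p(p-1)x^2\bigr).
\]
These have norm one in $L^p$ and $L^{p'}$, respectively. Since $a+a' = px$, the integral of their product is
\[
	\exp\bigl(\tfrac12(a^2+a'^2) + aa'\rho - \tfrac12p^2x^2\bigr) = e^{-\lambda(1-\rho)}. \qedhere
\]
\end{proof}

The second lemma provides a superposition of such exponentials which has a zero of high order at $w=1$ but is not small near $w = k^{-1/\kappa}$.

\begin{lemma}\label{lem:laplace}
For $k \ge 2$ let $s = k^{-1/\kappa}$ and
\[
	h(w) \coloneqq \Bigl(\frac{1-w^\kappa}{1+w^\kappa}\Bigr)^k\,\frac ws\,e^{-w/s} \qquad (w \in \overline{\Sigma_\alpha}).
\]
Then $h \ge \frac1{30}$ on $[s/2,s]$. Moreover, there is a complex measure $\nu$ on $\Gamma$ with
\[
	h(w) = \int_\Gamma e^{-\lambda w}\,d\nu(\lambda) \qquad (w \in \Sigma_\alpha)
\]
and $\norm\nu \le C_p$, where $C_p$ does not depend on $k$.
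\end{lemma}
\begin{proof}
On $[s/2,s]$ the first factor of $h$ is at least $(\frac{k-1}{k+1})^k \ge \frac19$, and the product of the other two is at least $\frac12e^{-1/2}>\frac3{10}$.

On $\overline{\Sigma_\alpha}$ we have $\Re w^\kappa \ge 0$. So $(1-w^\kappa)/(1+w^\kappa)$ has modulus at most one, and its derivative has modulus at most $2\kappa\abs w^{\kappa-1}$. Put $h_\pm(x) = h(xe^{\pm i\alpha})$ for $x \ge 0$ and $h_\pm(x) = 0$ for $x<0$. As $k = s^{-\kappa}$, we obtain
\[
	\abs{h_\pm(x)} + s\abs{h_\pm'(x)} \le C(1+x/s)^\kappa e^{-(x/s)\cos\alpha} \qquad (x>0).
\]
Here and below $C$ depends on $p$ only, and $\cos\alpha>0$ because $p \ne 2$. Since $h_\pm(0)=0$, it follows that $h_\pm \in W^{1,2}(\IR)$ with $\norm{h_\pm}_{L^2}^2 + s^2\norm{h_\pm'}_{L^2}^2 \le Cs$. Let $H_\pm(r) = \int h_\pm(x)e^{\pm irx}\,dx$. By the Cauchy--Schwarz inequality and Plancherel's theorem,
\[
	\int_\IR\abs{H_\pm(r)}\,dr \le \Bigl(\frac\pi s\Bigr)^{1/2}\Bigl(\int_\IR(1+s^2r^2)\abs{H_\pm(r)}^2\,dr\Bigr)^{1/2} \le C.
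\]
For $w \in \Sigma_\alpha$ and $x \ge 0$ we have $\Re(e^{\pm i\psi}w)>0$ and
\[
	\frac1{w - xe^{\pm i\alpha}} = e^{\pm i\psi}\int_0^\infty\exp(-re^{\pm i\psi}w)\,e^{\pm irx}\,dr.
\]
We insert this into Cauchy's formula for $h$ on $\Sigma_\alpha$, which is valid because $h$ decays exponentially. Fubini's theorem gives
\[
	h(w) = \frac1{2\pi}\sum_\pm\int_0^\infty\exp(-re^{\pm i\psi}w)\,H_\pm(r)\,dr.
\]
This is the required representation, with $\nu$ carried by the boundary of $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
(b) By a theorem of F.~Weissler~\cite{Wei79}, completed by P.~Ivanisvili and F.~Nazarov~\cite{IN22}, $T(z)$ is a contraction on the complex space $L^p(\Omega_n)$ whenever
\[
	\Bigl\lvert z \pm i\,\frac{p-2}{2\sqrt{p-1}}\Bigr\rvert \le \frac p{2\sqrt{p-1}} \quad \text{for both signs},
\]
that is, for $z$ in the closure of $\Lambda_\alpha$. By Fubini's theorem the same holds on $L^p(\Omega_n;L^p[0,1])$, and this passes to quotients. Now apply Lemma~\ref{lem:schwarz}.

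(a) Fix $k \ge 2$ and let $s$ and $h$ be as in Lemma~\ref{lem:laplace}. For a finitely supported measure $\nu$ on $\Gamma$ and $n \in \IN$ we define the polynomial
\[
	Q_{\nu,n}(z) \coloneqq \int_\Gamma\Bigl(\frac{1+z}2 + \frac{1-z}2\,e^{-2\lambda/n}\Bigr)^n\,d\nu(\lambda).
\]
As $n \to \infty$, it converges to $\int e^{-\lambda(1-z)}\,d\nu(\lambda)$ locally uniformly on $\IC$.

\emph{Step 1.} We claim that $\nu$ and $n$ can be chosen such that $Q = Q_{\nu,n}$ satisfies
\begin{equation}\label{eq:Q}
	\norm\nu \le C_p+1, \qquad Q^{(d)}(0) = 0 \ \ (d<k), \qquad \Re Q \ge \tfrac1{40} \text{ on } [1-s,1-s/2].
\end{equation}
Discretizing the measure of Lemma~\ref{lem:laplace}, we find finitely supported measures $\nu_l$ of norm at most $C_p$ whose Laplace transforms converge to $h$ pointwise on $\Sigma_\alpha$. By Vitali's theorem the convergence is locally uniform. If $n_l \to \infty$ fast enough, then $Q_{\nu_l,n_l}(z) \to h(1-z)$ locally uniformly on $1-\Sigma_\alpha$. This open set contains $0$ and $[1-s,1-s/2]$. The limit vanishes to order $k$ at $z=0$, so the first $k$ Taylor coefficients of $Q_{\nu_l,n_l}$ tend to zero.

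To make them vanish we use the point masses $\delta_0, \ldots, \delta_{k-1}$ at the integers $0, \ldots, k-1 \in \Gamma$. The matrix of the first $k$ Taylor coefficients of the polynomials $Q_{\delta_j,n_l}$ converges to $(e^{-j}j^d/d!)_{0 \le j,d<k}$. This is a Vandermonde matrix with rescaled rows and columns, so it is invertible. Hence there are scalars $b_{l,j} \to 0$ such that, for large $l$, the measure $\nu = \nu_l - \sum_jb_{l,j}\delta_j$ and $n = n_l$ satisfy the second condition in~\eqref{eq:Q}. For large $l$ the other two conditions hold as well.

\emph{Step 2.} Write $\nu = \sum_jc_j\delta_{\lambda_j}$ with distinct $\lambda_j$ and $c_j \ne 0$, and let $u_j, v_j$ be the maps which Lemma~\ref{lem:factor} associates with $\lambda_j$. Let $Y_k$ be the $\ell^p$-sum of copies of $L^p(\gamma_n)$ indexed by $j$, and put
\[
	U(\omega) \coloneqq \bigl(c_j\abs{c_j}^{-1/p'}u_j(\omega)\bigr)_j \in Y_k, \qquad V(\eta) \coloneqq \bigl(\abs{c_j}^{1/p'}v_j(\eta)\bigr)_j \in Y_k^*.
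\]
Then $\norm{U(\omega)} = \norm\nu^{1/p}$ and $\norm{V(\eta)} = \norm\nu^{1/p'}$. With $\omega\eta$ denoting the coordinatewise product,
\[
	\langle U(\omega),V(\eta)\rangle = F(\omega\eta), \qquad F(\omega) \coloneqq \int_\Gamma\prod_{i=1}^ne^{-\lambda(1-\omega_i)/n}\,d\nu(\lambda).
\]
Computing coordinate by coordinate, we see that $(T(z)F)(1,\ldots,1) = Q(z)$. As $F$ is symmetric, the coefficient of $z^d$ in $Q$ therefore equals $\binom nd\widehat F(S)$ for any $S$ with $\abs S = d$. By~\eqref{eq:Q}, $\widehat F(S) = 0$ for $\abs S<k$.

Let $X_k$ be the quotient of $Y_k$ by the common kernel of the functionals $V(\eta)$, and let $f(\omega) \in X_k$ be the class of $U(\omega)$. Since $\langle\widehat U(S),V(\eta)\rangle = \widehat F(S)w_S(\eta)$, we have $f \in \mathcal{T}_k(X_k)$. The $V(\eta)$ act on $X_k$ with the same norm, and
\begin{equation}\label{eq:diagonal}
	\norm{f(\omega)} \le \norm\nu^{1/p}, \qquad \langle(T(z)f)(\omega),V(\omega)\rangle = Q(z) \qquad (\omega \in \Omega_n).
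\end{equation}

\emph{Step 3.} Define $t_1<t_2$ by $e^{-t_1} = 1-s/2$ and $e^{-t_2} = 1-s$. Then $t_2 \ge s$ and $t_2-t_1 \ge s/2$. By~\eqref{eq:Q} and~\eqref{eq:diagonal},
\[
	\norm{e^{-t_2\Delta}f}_q \ge \tfrac1{40}\norm\nu^{-1/p'} \ge \frac{\norm f_q}{40(C_p+1)}.
\]
In particular $f \ne 0$. Because the semigroup is contractive, the same lower bound holds for all $t \le s$. Next, let $g = \int_{t_1}^{t_2}e^{-t\Delta}f\,dt \in \mathcal{T}_k(X_k)$. Then $\norm g_q \ge \frac s{80}\norm\nu^{-1/p'}$ by~\eqref{eq:Q} and~\eqref{eq:diagonal}, whereas
\[
	\norm{\Delta g}_q = \norm{e^{-t_1\Delta}f - e^{-t_2\Delta}f}_q \le 2\norm\nu^{1/p}.
\]
Hence $\norm{\Delta g}_q \le 160(C_p+1)s^{-1}\norm g_q$.

Finally, let $X$ be the $\ell^p$-sum of the $X_k$ for $k \ge 2$. It is a quotient of the $\ell^p$-sum of the $Y_k$, which is isometric to $L^p[0,1]$. If~\eqref{eq:MN} held in $X$ with some exponent $\kappa' \in [1,\kappa_p)$, the choice $t = k^{-1/\kappa_p}$ would force $k^{1-\kappa'/\kappa_p}$ to stay bounded, which is absurd.
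\end{proof}

\begin{remark}[On the dependence on $K(X)$]
For $p>2$ the space $X$ of Theorem~\ref{thm:counter} satisfies $\tau_2(X) \le \sqrt p$ by Khintchine's inequality, so $K(X) \le 16\sqrt p$ by Theorem~\ref{thm:sharp}. On the other hand, $\alpha_p \le \pi/\sqrt p$ and thus $\kappa_p \ge \sqrt p/2 \ge K(X)/32$. The exponent in Corollary~\ref{cor:tail} is therefore optimal up to an absolute factor.
\end{remark}

\begin{remark}[On the scalar case]
The function $U$ in the above proof need not lie in a tail space; its low degree coefficients are only known to vanish in the quotient. So Theorem~\ref{thm:counter} does not decide the conjecture for $X=\IC$. It does exclude the most natural strategy. Suppose that for all $n$, $k$ and $t$ there were an operator $\sum_dm_dR_d$ of norm at most $Ce^{-ckt}$ on $L^p(\Omega_n)$ with $m_d = e^{-td}$ for $d \ge k$. This bound would pass to all quotients of $L^p$, contradicting Theorem~\ref{thm:counter} when $p \ne 2$.
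\end{remark}

\end{document}
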